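\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{{\mathbf R}}
\newcommand\C{{\mathbf C}}
\newcommand\Z{{\mathbf Z}}
\newcommand\T{{\mathbf T}}
\newcommand\Sch{{\mathcal S}}
\newcommand\LL{{\mathcal L}}
\newcommand\NN{{\mathcal N}}
\newcommand\RR{{\mathcal R}}
\newcommand\JJ{{\mathcal J}}
\newcommand\II{{\mathcal I}}
\newcommand\PP{{\mathcal P}}
\newcommand\eps{\varepsilon}
\newcommand\ee{{\mathfrak e}}
\newcommand\bF{\overline F}
\newcommand\jb[1]{\langle #1\rangle}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
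\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Instability by blow-up for granular gases]{Instability by blow-up of
homogeneous cooling for the inelastic Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Boltzmann equation for inelastic hard spheres in a periodic box.
We show that in a fixed, sufficiently large box, homogeneous cooling is
unstable by blow-up: an arbitrarily small perturbation of the mean velocity
can make the density infinite in finite time. The blow-up time can be any
large number, the blow-up set can be any finite set, and we give the exact
order of the density and of the temperature up to the singularity. Among data
with the symmetries of the cube, the phenomenon occurs on an open set. We
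assume only that the cooling profile is stable for the spatially homogeneous
equation, which is known for weakly inelastic spheres. The proof uses a frame
carried by a pressureless flow, a rescaling of velocities which depends on the
fluid particle, and a topological argument for finitely many unstable modes.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem and the main results}
A dilute granular gas is described by the equation
\begin{equation}\label{B}
\partial_tf+v\cdot\nabla_xf=\frac1\eps\,Q(f,f),\qquad
x\in\T^d=(\R/2\pi\Z)^d,\quad v\in\R^d,
\end{equation}
where $d\ge2$, $f\ge0$, and $\eps>0$ is the ratio of the mean free path to the
size of the box. The symmetric bilinear operator $Q$ is given by
\[
\int Q(f,g)\varphi\,dv=\frac12\iiint f(v)g(v_*)\,|v-v_*|\,
\big(\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)\big)\,b\,d\sigma\,dv\,dv_*,
\]
\[
v'-v=v_*-v_*'=\frac{1+\ee}4\big(|v-v_*|\sigma-(v-v_*)\big),\qquad\sigma\in\mathbf S^{d-1}.
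\]
Here $\ee\in(0,1)$ is the restitution coefficient, and
$b=b\big(\sigma\cdot\frac{v-v_*}{|v-v_*|}\big)\ge0$ satisfies
$\int b\,d\sigma=1$. Hard spheres in dimension three correspond to a constant
$b$. The density, mean velocity and temperature are defined by
\[
\rho=\int f\,dv,\qquad\rho\,\bar v=\int vf\,dv,\qquad
d\,\rho\,\theta=\int|v-\bar v|^2f\,dv.
\]
We write $\Sch$ for the smooth functions which decay rapidly in $v$ together
with their derivatives. A nonnegative datum in $\Sch$ gives rise to a unique
maximal solution with values in $\Sch$ (Lemma~\ref{L:local}).

Collisions preserve mass and momentum but lose energy, so a homogeneous gas
cools down. In the variables
\begin{equation}\label{selfsim}
f(t,x,v)=e^{ds}F(s,x,e^sv),\qquad e^s=1+t/\eps,
\end{equation}
Equation \eqref{B} becomes
\begin{equation}\label{Bs}
\partial_sF+\eps\,w\cdot\nabla_xF=Q(F,F)-\dv_w(wF).
\end{equation}
A \emph{cooling profile} is a function $0\le G\in\Sch(\R^d)$ of mass one and
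momentum zero such that $Q(G,G)=\dv(wG)$. The corresponding solution of
\eqref{B} is the homogeneous cooling state. Its temperature is proportional to
$(1+t/\eps)^{-2}$, as predicted by P.~Haff \cite{Ha}. S.~Mischler and
C.~Mouhot constructed such profiles \cite{MM06}. For $\ee$ close to $1$, they
proved that the profile is unique and stable under perturbations which do not
depend on $x$ \cite{MM09}.

Perturbations which depend on $x$ behave differently. I.~Goldhirsch and
G.~Zanetti \cite{GZ} and S.~McNamara \cite{McN} found that in a large box a
cooling gas does not remain homogeneous, and forms dense clusters. The question
we address is whether this instability can end in a singularity of \eqref{B}.

It has been studied mostly on hydrodynamic models. Without viscosity and heat
conduction, these have solutions whose density blows up \cite{ELM,FMAL,Ro}. In
\cite{ELM}, the flow close to the singularity is found to be pressureless. With
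dissipation, I.~Kolvin, E.~Livne and B.~Meerson \cite{KLM} gave formal and
numerical evidence of blow-up in dimension two. The rigorous results on
\eqref{B} that we know from the literature concern regimes without clusters:
data near vacuum in the whole space \cite{Al}, a heated and weakly
inhomogeneous gas \cite{Tr}, and the nearly elastic regime of R.~Alonso,
B.~Lods and I.~Tristani \cite{ALT}. In this last work $1-\ee$ is at most a
small multiple of $\eps^2$, and the homogeneous cooling state is shown to be
stable. We refer to \cite{Vi,CHMR} for surveys, and to \cite{JR} for the
pressureless limit in dimension one.

Here $\ee$ is fixed and the box is large. The linearization of the right hand
side of \eqref{Bs} is
\[
\LL h=2Q(G,h)-\dv(wh).
\]
Our hypothesis involves only the spatially homogeneous equation.

\begin{hyp}\label{H}
$G$ is a cooling profile, $0\le f_0\in\Sch(\R^d)$ has mass one and momentum
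zero, and:
\begin{enumerate}
\item $e^{s\LL}h\to0$ in $L^1$ as $s\to+\infty$, for every
$h\in C_c^\infty(\R^d)$ with zero mass and momentum;
\item the solution $\bF(s,w)$ of \eqref{Bs} with $\bF(0)=f_0$ tends to $G$ in
$L^1$ as $s\to+\infty$.
\end{enumerate}
\end{hyp}

The second condition is empty when $f_0=G$. Both hold for weakly inelastic
spheres, see \S\ref{s:appl}.

\begin{theorem}\label{T:main}
Let Assumption~\ref{H} hold, and let $Z\subset\T^d$ be finite and not empty.
There are $D$, $C$ and $\eps_0\in(0,\frac1{2C})$ with the following property.
Fix $\eps\in(0,\eps_0]$. For every sufficiently large $T$, there is a vector
field $U$, which is a trigonometric polynomial of degree at most $D$ with
\[
\|U\|_{L^\infty}\le C\,T^{-1+C\eps},
\]
such that the solution of \eqref{B} with $f(0,x,v)=f_0(v-U(x))$ blows up
exactly at time $T$. On $[0,T)\times\T^d$, it satisfies
\begin{equation}\label{rates}
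\frac1C\le\rho\,\Delta^{d}\le C,\qquad
\frac1C\le\frac{(1+t/\eps)^2\,\theta}{\Delta^{2d-2}}\le C,\qquad
\text{where }\Delta=\frac{T-t}T+\dist(x,Z)^{2/3}.
\end{equation}
\end{theorem}

\begin{remark}
The order of the quantifiers is the main point. The box is fixed first, and
then $U\to0$ in every $C^k$ norm as $T\to\infty$. The homogeneous datum $f_0$,
whose solution is global, is thus a limit in $\Sch$ of data which blow up.
These data all have the same uniform density and temperature as $f_0$.
\end{remark}

\begin{remark}
On $Z$, the density grows like $(T-t)^{-d}$ and the temperature vanishes like
$(T-t)^{2d-2}$. The pressure $\rho\theta$ stays bounded. At time $T$ the
density is of order $\dist(x,Z)^{-2d/3}$, so no Dirac mass has formed yet.
\end{remark}

Let $\Gamma$ be the group of signed permutation matrices. We call $f$
\emph{symmetric} if $f(Rx,Rv)=f(x,v)$ for all $R\in\Gamma$. In this class the
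blow-up is stable.

\begin{theorem}\label{T:stable}
Let Assumption~\ref{H} hold, with $f_0$ symmetric, and let $Z=\{0\}$. For fixed
$\eps\le\eps_0$ and large $T$, there is $U$, with degree and size as in
Theorem~\ref{T:main}, such that $f_0(v-U(x))$ is symmetric and the following
holds. Every symmetric nonnegative datum in some neighborhood of $f_0(v-U(x))$
in $\Sch$ blows up at a time $T'=T(1+O(\eps))$, and the solution satisfies
\eqref{rates} with $T'$ in place of $T$.
\end{theorem}

We make no claim about generic perturbations without symmetry, nor about the
smallest box in which blow-up occurs. Let us also mention that blow-up has
recently been studied for the elastic Boltzmann equation with kernels harder
than hard spheres \cite{JSWZZ}. The present singularity is specific to
inelastic collisions, since it requires the gas to cool while it is compressed.

\subsection{Strategy of the proof}
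Collisions reduce the thermal speed and leave the mean velocity unchanged. In
\eqref{Bs}, this appears as the unstable eigenvalue $\LL\nabla G=\nabla G$. We
first use this instability to reach, from arbitrarily small data, a state whose
mean velocity is close to a prescribed field $u$. As in E.~Grenier's method
\cite{Gr}, precise linear estimates are needed for finitely many frequencies
only, because the other ones are produced at a high order in the amplitude.

From then on, we expect the gas to follow the pressureless flow
$y\mapsto y+tu(y)$. We choose $u$ so that this map first degenerates on $Z$,
and in all directions at once. At a time $\sigma$ before the singularity, the
density is of order $\sigma^{-d}$, and the balance between compression and
cooling gives a thermal speed of order $\eps\sigma^{d-1}$. In the remaining
time, thermal motion moves a particle by $\eps\sigma^d$, whereas the flow
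varies over distances $\sigma^{3/2}$. Since $d>3/2$, distinct fluid particles
decouple. We rescale velocities separately at each of them (such rescalings are
used for numerical purposes in \cite{FR}). This gives a family of homogeneous
equations, coupled by a small term which loses one derivative. The loss is
compensated by a rough estimate whose growth rate does not depend on the number
of derivatives.

The mean velocity remains unstable during the collapse: an error on it grows
like $\sigma^{-d}$ relative to the thermal speed. This is harmless if the error
vanishes to order $2d+1$ on $Z$. Compensating polynomial growth by flatness at
the singular point is a device used for the Schr\"odinger equation in
\cite{BW,BCD}. We achieve the flatness by a topological argument in finite
dimension, of the type used in \cite{MZ}.

\subsection{Application to weakly inelastic spheres}\label{s:appl}
Suppose that $b$ is Lipschitz, nondecreasing, convex, and bounded above and
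below by positive constants. By \cite[Theorem~1.1 and \S5]{MM09}, for $\ee$
close to $1$:
\begin{itemize}
\item there is a unique cooling profile $G$;
\item $e^{s\LL}$ decays exponentially on the functions of
$L^1(e^{|w|^{1/2}}dw)$ with zero mass and momentum;
\item a homogeneous solution of mass one and momentum zero converges to the
profile in $L^1(\jb w^2dw)$, provided $1-\ee$ is small in terms of the energy
and the third moment of its initial datum.
\end{itemize}
In \cite{MM09} velocities are rescaled by $1+(1-\ee)t/\eps$ rather than by
$1+t/\eps$. The ratio of these factors has a positive limit, so this only
dilates the profile. Assumption~\ref{H} follows.

\begin{corollary}
Consider hard spheres in dimension three or, in any dimension $d\ge2$, a kernel
$b$ as above. Let $0\le f_0\in\Sch(\R^d)$ have mass one and momentum zero, for
instance a Maxwellian. There is $\ee_*<1$ such that for every
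$\ee\in[\ee_*,1)$, Theorem~\ref{T:main} applies to $f_0$ and to the cooling
profile. So does Theorem~\ref{T:stable}, when $f_0$ is symmetric.
\end{corollary}

For smaller $\ee$, and for the kernel of hard disks (which is not bounded
below), our results remain conditional on Assumption~\ref{H}.

\subsection{Structure of the paper}
Section~\ref{s:lin} contains the estimates on $\LL$, and \S\ref{s:early} the
growth of the perturbation. In \S\ref{s:frame} we introduce the moving frame
and reduce the collapse to an a priori estimate, which is proved in
\S\ref{s:rough} and \S\ref{s:point}. We conclude in \S\ref{s:top}. Two
appendices deal with the collision operator and with local existence.

\section{The linearized operator}\label{s:lin}

\subsection{General estimates}
For a complex function $h$ of $w\in\R^d$, set
\[
|h|_r=\int|h|\jb w^rdw,\qquad\mu(h)=\int h\,dw,\qquad P(h)=\int wh\,dw.
\]
We use the norms
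\[
\|h\|_{X^{n,r}}=\sum_{|\gamma|\le n}|\partial^\gamma h|_{r-|\gamma|},\qquad
\|F\|_{Y^{n,r}}=\sum_{|\beta|\le n}\int_{\T^d}|\partial_{x,w}^\beta F|_{r-|\beta|}\,dx.
\]
If $X=X^{n,r}$, we write $X_+=X^{n,r+1}$. Differential inequalities are
understood in the sense of distributions. The next lemma is proved in
Appendix~\ref{s:coll}.

\begin{lemma}\label{L:coll}
For $r\ge2$ and $g\ge0$,
\begin{align}
|Q(h_1,h_2)|_r&\le C_r\big(|h_1|_{r+1}|h_2|_0+|h_1|_0|h_2|_{r+1}\big),\label{bil}\\
\int Q(g,g)\jb w^r&\le-c_r|g|_0|g|_{r+1}+C_r|g|_1|g|_r,\label{pov}\\
\re\int2Q(g,h)\,\overline{\sgn h}\,\jb w^r&\le-c_r|g|_0|h|_{r+1}+C_r|g|_{r+1}|h|_0.\label{kato}
\end{align}
\end{lemma}

Since $Q$ commutes with translations, it obeys the Leibniz rule. Hence
\begin{equation}\label{bilX}
\|Q(h_1,h_2)\|_X\lesssim\|h_1\|_X\|h_2\|_{X_+}+\|h_1\|_{X_+}\|h_2\|_X.
\end{equation}
For a bounded real matrix $M$ and any $\vartheta>0$, we also have
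\begin{equation}\label{drift}
-\re\int\dv(Mwh)\,\overline{\sgn h}\,\jb w^r\le r|M|\,|h|_r
\le\vartheta|h|_{r+1}+C_{\vartheta,r}|h|_0.
\end{equation}

\subsection{A dissipative norm}

\begin{proposition}\label{P:lyap}
There is $n_0$ with the following property. Let $n\ge n_0$, $r\ge n+3$ and
$X=X^{n,r}$. There are an equivalent norm $\NN$ on $X$ and $c>0$ such that, if
\begin{equation}\label{lin}
\partial_sh=\LL h+\dv(Bwh)+\Phi
\end{equation}
with a real matrix $|B(s)|\le c$, then
\begin{equation}\label{lyap}
\frac d{ds}\NN(h)+c\|h\|_{X_+}\lesssim|\mu(h)|+|P(h)|+\|\Phi\|_X.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} In the first two steps we only need $r\ge n+2$. Let
$h_\gamma=\partial^\gamma h$. We have
$\partial^\gamma\dv(wh)=\dv(wh_\gamma)+|\gamma|h_\gamma$. So for $m\ge2$,
\eqref{bil}, \eqref{kato} and \eqref{drift} give
\begin{multline*}
\frac d{ds}|h_\gamma|_m+c_m|h_\gamma|_{m+1}+|\gamma|\,|h_\gamma|_m
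\le A_m|h_\gamma|_0+|\partial^\gamma\Phi|_m\\
+C\sum_{|\gamma'|<|\gamma|}|h_{\gamma'}|_{m+1}
+C|B|\sum_{|\gamma'|=|\gamma|}|h_{\gamma'}|_m,
\end{multline*}
where $A_m$ does not depend on $\gamma$. Assume $n\ge A_2+1$ and put
\[
\|h\|'=\sum_{|\gamma|\le n}\vartheta_2^{|\gamma|}
\big(|h_\gamma|_2+\vartheta_1|h_\gamma|_{r-|\gamma|}\big).
\]
Choose $\vartheta_1$ so that $\vartheta_1A_{r-n}\le1$. Then the terms
$|h_\gamma|_0$ with $|\gamma|=n$ are absorbed by $n|h_\gamma|_2$. The two sums
are absorbed if $\vartheta_2$ and $|B|$ are small. Finally, for $|\gamma|<n$
and any $\vartheta>0$ we have
$|h_\gamma|_0\le\vartheta\|h\|_X+C_\vartheta|h|_0$. We obtain
\begin{equation}\label{LY}
\frac d{ds}\|h\|'+c\|h\|_{X_+}\le C|h|_0+C\|\Phi\|_X.
\end{equation}

\emph{Step 2.} With $B=0$ and $\Phi=0$, \eqref{LY} and the case $\gamma=0$,
$m=2$ above yield
\[
\|e^{s\LL}h\|_X\le Ce^{-cs}\|h\|_X+C(s)|h|_2.
\]
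The unit ball of $X$ is precompact for $|\cdot|_2$. Under these two conditions,
Hennion's theorem \cite{He} states that the essential spectral radius of
$e^\LL$ is at most $e^{-c}$. We apply it on the invariant subspace
$X^\perp=\{\mu=0,\ P=0\}$. The spectral projector of $e^\LL$ associated with
$\{|z|\ge1\}$ then has finite rank, so it vanishes on every $h$ whose orbit
tends to $0$ in $X$. By Assumption~\ref{H} and \eqref{LY}, such $h$ are dense
in $X^\perp$. The projector is therefore zero, and $e^{s\LL}$ decays
exponentially on $X^\perp$.

\emph{Step 3.} Take $n_0\ge A_2+2$, so that Step~2 applies to $X^{n-1,r-2}$.
Let $h^\perp=h-\mu(h)G+P(h)\cdot\nabla G$. Following \cite{GMM}, consider
\[
I(h)=\int_0^\infty|e^{s\LL}h^\perp|_0\,ds\lesssim\|h\|_{X^{n-1,r-2}}.
\]
We have $(\LL h)^\perp=\LL h^\perp+\mu(h)\LL G$ and
$\|\dv(Bwh)\|_{X^{n-1,r-2}}\lesssim|B|\,\|h\|_X$. Hence, along \eqref{lin},
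\[
\frac d{ds}I(h)\le-|h^\perp|_0+C\big(|\mu(h)|+|B|\,\|h\|_X+\|\Phi\|_X\big).
\]
We take for $\NN$ the sum of $\|\cdot\|'$ and a large multiple of $I$, and then
decrease the bound on $|B|$.
\end{proof}

\subsection{Linearization around the homogeneous solution}
Let $\LL_sh=2Q(\bF(s),h)-\dv(wh)$.

\begin{lemma}\label{L:hom}
We have $\bF(s)\to G$ in $\Sch$. For $X$ as in Proposition~\ref{P:lyap}, there
are norms $\NN_s$, $s\ge0$, uniformly equivalent to that of $X$, such that the
solutions of $\partial_sh=\LL_sh+\Phi$ satisfy \eqref{lyap} with $\NN_s$ in
place of $\NN$.
\end{lemma}

\begin{proof}
The energy $E$ of $\bF$ satisfies $E'\le2E-cE^{3/2}$ by Jensen's inequality, so
it is bounded. By \eqref{pov} all moments are bounded. By \eqref{kato} and
induction on the number of derivatives, $\bF$ is bounded in $\Sch$ on bounded
intervals. Let $h=\bF-G$. Assumption~\ref{H} and the moment bounds give
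$\zeta:=|h|_{nr}\to0$. The Gagliardo--Nirenberg inequality on unit cubes,
followed by H\"older's inequality, shows that
\[
|\partial^\gamma h|_r\lesssim\zeta^{1-|\gamma|/n}\|h\|_X^{|\gamma|/n},\qquad|\gamma|<n.
\]
Together with \eqref{bil}, this gives
$\|Q(h,h)\|_X\lesssim\zeta(\|h\|_{X_+}+\zeta)$. Since $\mu(h)=0$ and $P(h)=0$,
\eqref{lyap} implies that $h\to0$ in $X$.

For $s\ge s_1$ large, the term $2Q(\bF-G,\cdot)$ is thus absorbed in
\eqref{lyap}, and we take $\NN_s=\NN$. For all $s$, Lemma~\ref{L:coll} shows
that the solutions of $\partial_sh=\LL_sh+\Phi$ satisfy
\begin{equation}\label{crude}
\frac d{ds}\|h\|_X+c\|h\|_{X_+}\le C\|h\|_X+\|\Phi\|_X.
\end{equation}
For $s<s_1$ we take $\NN_s=C'e^{-Cs}\|\cdot\|_X$, with $C'$ so large that the
jump at $s_1$ is downward.
\end{proof}

\section{Leaving the homogeneous state}\label{s:early}

Let $\PP_D$ be the space of real vector fields on $\T^d$ with frequencies in
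$\{|k|_\infty\le D\}$.

\begin{proposition}\label{P:early}
Fix $D\ge1$, $M>0$, $n\ge\max(n_0,2d)$ and $r\ge n+3$. There is $C$ such that
the following holds if $\eps$ is small and $s_*\ge s_0(\eps)$. There is a
linear map $u\mapsto U$ on $\PP_D$, of norm at most
$C\eps e^{-(1-C\eps)s_*}$, such that for $\|u\|_{L^\infty}\le M$ the solution
of \eqref{Bs} with $F(0)=f_0(w-U(x))$ exists on $[0,s_*]$ and satisfies
\begin{equation}\label{early}
\sup_{0\le s\le s_*}\|F-\bF\|_{Y^{n,r}}\le C\eps,\qquad
\|F(s_*)-G(w-\eps u(x))\|_{Y^{n,r}}\le C\eps^2.
\end{equation}
If $f_0$ is symmetric, this map commutes with the action of $\Gamma$.
\end{proposition}

\begin{proof}
Let $X=X^{n,r}$.

\emph{Step 1: the linear solution.} For $|k|_\infty\le D$ and
$0\neq P_0\in\C^d$, solve
\[
\partial_s\phi=\LL_s\phi-i\eps(k\cdot w)\phi,\qquad\phi(0)=-P_0\cdot\nabla f_0.
\]
Let $P=P(\phi)$ and $\psi=\phi+P\cdot\nabla\bF$. Then $P(0)=P_0$, $\psi(0)=0$
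and $P(\psi)=0$. Since $\partial_s\nabla\bF=\LL_s\nabla\bF-\nabla\bF$,
\begin{gather*}
P'-P=-i\eps\int(k\cdot w)w\phi,\qquad\mu(\psi)'=-i\eps\,k\cdot P,\\
\partial_s\psi=\LL_s\psi-i\eps(k\cdot w)\phi+(P'-P)\cdot\nabla\bF.
\end{gather*}
As long as $\|\psi\|_{X_+}\le|P|$, we have $|P|'\ge(1-C\eps)|P|$, hence
$|\mu(\psi)|\lesssim\eps|P|$. Apply Lemma~\ref{L:hom} in the space $X_+$. The
part of the source which contains $\psi$ is absorbed by the left hand side, and
since $|P|$ increases we get $\|\psi\|_{X_+}\lesssim\eps|P|$. By continuity
these bounds hold for all $s$.

In particular $P_0\mapsto P(s_*)$ is invertible. For each $k$, we choose $P_0$
so that $P(s_*)=\eps\widehat u(k)$, and we set $\widehat U(k)=P_0$. This
defines a real field $U$, with the stated bound and equivariance. Let
$H=\sum_k\phi_ke^{ik\cdot x}$ be the corresponding linear solution. Then
\begin{equation}\label{Hlin}
\|\phi_k(s)\|_{X_+}\lesssim\eps e^{\frac34(s-s_*)},\qquad
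H(s_*)=-\eps u\cdot\nabla\bF(s_*)+O(\eps^2).
\end{equation}

\emph{Step 2: the remainder.} Write $F=\bF+H+W$, so that
\[
\partial_sW_k=\LL_sW_k-i\eps(k\cdot w)W_k+\Phi_k,\qquad\Phi=Q(H+W,H+W),
\]
the index $k$ denoting Fourier coefficients. Let
$\|h\|_k=\sum_{|\gamma|\le n}\jb k^{n-|\gamma|}|\partial^\gamma h|_{r-|\gamma|}$,
and define $\|h\|_{k,+}$ in the same way with $r+1$. The commutator of
$\partial^\gamma$ and $k\cdot w$ is bounded for $\|\cdot\|_k$. So, as in
\eqref{crude},
\[
\frac d{ds}\|W_k\|_k+c\|W_k\|_{k,+}\le C_*\|W_k\|_k+\|\Phi_k\|_k,
\]
uniformly in $k$, $s$ and $\eps\le1$. Fix an integer $N\ge3$ with
$\frac34N\ge C_*$.

For $|k|_\infty\ge ND$ we put $E_k=\|W_k\|_k$. For the finitely many other $k$,
we put $E_k=\NN_s(W_k)+L(|\mu(W_k)|+|P(W_k)|)$. The operator $\LL_s$ acts on
$\mu$ and $P$ as multiplication by $0$ and $1$. Lemma~\ref{L:hom} thus gives,
for $L$ large and then $\eps$ small,
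\[
E_k'+c\|W_k\|_{k,+}\le\tfrac32E_k+C\|\Phi_k\|_k.
\]
Now set $\nu(k)=\min\big(N,\max(2,|k|_\infty/D)\big)$ and
\[
\mathcal E=\sum_ke^{\frac34\nu(k)(s_*-s)}E_k,\qquad
\mathcal D=\sum_ke^{\frac34\nu(k)(s_*-s)}\|W_k\|_{k,+}.
\]
For every $k$, the decay of the weight compensates the growth of $E_k$. The
function $\nu$ is subadditive. It increases by at most $1$ when a frequency of
$H$ is added, and it equals $2$ on sums of two frequencies of $H$. Therefore
\eqref{bil} and \eqref{Hlin} yield
\[
\mathcal E'+c\mathcal D\le C(\eps+\mathcal E)(\eps+\mathcal D).
\]
Expand $W(0)=f_0(w-U)-f_0+U\cdot\nabla f_0$ in powers of $U$. For $2\le m<N$,
the term of degree $m$ is $O(\eps^me^{-3ms_*/4})$, and $\nu\le m$ on its
frequencies. The remainder is $O(\eps^Ne^{-3Ns_*/4})$ in $\Sch$. Hence
$\mathcal E(0)\lesssim\eps^2$. Since $\mathcal D\gtrsim\mathcal E$, a
continuity argument gives $\mathcal E\lesssim\eps^2$ for $s\le s_*$, and the
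solution exists up to $s_*$ by Lemma~\ref{L:local}. We conclude with
\eqref{Hlin}, taking $s_0$ so large that
$\|\bF(s)-G\|_{X^{n+1,r+1}}\le\eps^2$ for $s\ge s_0$.
\end{proof}

\section{Introducing a moving frame}\label{s:frame}

Given $T$, define $s_*$ by $e^{s_*}=\eps(T+\eps)$. If $F$ solves \eqref{Bs},
then
\begin{equation}\label{rescale}
f(t,x,v)=(t/\eps)^dF\big(s_*+\log(t/\eps^2),\,x,\,tv/\eps\big)
\end{equation}
solves \eqref{B}. This is the solution \eqref{selfsim} in new units: the new
time is $(t_{\rm old}+\eps)/(T+\eps)$, and velocities are multiplied by
$T+\eps$. We use these units from now on. The time $s_*$ has become $t=\eps^2$,
and $T$ has become $1$.

\subsection{The frame}
Let $\delta(y)=\dist(y,Z)$. Fix $c_0>0$ and a bounded subset of
$C^\infty(\T^d;\R^d)$. We call $(u,\tau)$ \emph{admissible} if $u$ belongs to
this subset, $u=0$ on $Z$, $\tau\in[\frac12,2]$, and
\begin{equation}\label{adm}
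\Big|\nabla u+\frac I\tau\Big|\le\frac{\delta^2}{c_0},\qquad
\Big(\nabla u+\frac I\tau\Big)\zeta\cdot\zeta\ge c_0\delta^2|\zeta|^2\quad(\zeta\in\R^d).
\end{equation}
All estimates are uniform over admissible pairs. For $0<t<\tau$ and
$y\in\T^d$, set
\begin{gather*}
A=I+t\nabla u,\qquad a=(\det A)^{1/d},\qquad S=\int_0^ta^{-d-1}dt',\qquad
\lambda=\frac\eps{aS},\qquad\kappa=\frac{\partial_tS}S,\\
B=\frac1\kappa\Big(\nabla u\,A^{-1}-\frac{\tr(\nabla u\,A^{-1})}dI\Big),\qquad
\ell=(\tau-t+\delta^2)^{1/2},\qquad\eta=\frac{t\delta^2}{\ell^2}.
\end{gather*}
Here $\lambda$ is the expected thermal speed, $\kappa$ the collision rate, $B$
the shear, and $\ell$ the scale on which they vary. Note that $\ell$ is
bounded, decreasing in $t$ and $1$-Lipschitz in $y$. We write
$\varphi\preceq\psi$ when
\[
|\varphi|\lesssim\psi,\qquad\text{and}\quad
|\partial_y^\alpha\varphi|\le C_\alpha\,t\,\ell^{-|\alpha|}\psi\quad\text{for }\alpha\ne0.
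\]

\begin{lemma}\label{L:frame}
We have
\[
A^{\pm1},\,a^{\pm1}\preceq\ell^{\pm2},\quad
S^{\pm1}\preceq(t\ell^{-2d})^{\pm1},\quad
\kappa^{\pm1}\preceq(t\ell^2)^{\mp1},\quad
\lambda^{\pm1}\preceq(\eps\ell^{2d-2}/t)^{\pm1},
\]
\[
|B|\lesssim\eta,\qquad|\partial_y^\alpha B|\lesssim t\ell^{-|\alpha|},\qquad
\eta\le t,\qquad\partial_t\eta\approx\kappa\eta.
\]
The map $y\mapsto x=y+tu(y)$ is a diffeomorphism of $\T^d$, and
$\ell^2\approx\tau-t+\dist(x,Z)^{2/3}$.
\end{lemma}

\begin{proof}
Write $A=(1-t/\tau)I+t(\nabla u+I/\tau)$ and note that
$\ell^2\approx1-t/\tau+t\delta^2$. Then $|A|\lesssim\ell^2$ and
$A\zeta\cdot\zeta\gtrsim\ell^2|\zeta|^2$. By \eqref{adm}, $\nabla^2u$ vanishes
on $Z$, so $A\preceq\ell^2$. Next,
$S\approx\int_0^t\ell^{-2d-2}dt'\approx t\ell^{-2d}$. The first line and the
bounds on $\partial^\alpha_yB$ follow from the chain rule and the monotonicity
of $\ell$.

Since $t\nabla u\,A^{-1}=I-A^{-1}$, the matrix $-\kappa tB$ is the traceless
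part of $A^{-1}$. As $|A-aI|\lesssim t\delta^2$, this part is
$O(t\delta^2\ell^{-4})$, whence $|B|\lesssim\eta$. Moreover
$\partial_t\eta=\eta(\tau+\delta^2)/(t\ell^2)$.

The lift of $y\mapsto x$ to $\R^d$ is strongly monotone, hence a
diffeomorphism, and it fixes the points of $Z$. Integrating the two bounds on
$A$ along segments from points of $Z$ to $y$ gives
$\delta^3\lesssim\dist(x,Z)\lesssim\ell^3$, which is the last claim.
\end{proof}

Define $g$ by
\[
f(t,x,v)=(a\lambda)^{-d}g(t,y,w),\qquad x=y+tu(y),\quad v=u(y)+\lambda(t,y)w,
\]
so that $f\,dx\,dv=g\,dy\,dw$. Free motion reads
\[
\dot y=\lambda A^{-1}w,\qquad
\dot w=-\Big(\nabla u\,A^{-1}+\frac{\partial_t\lambda}\lambda\Big)w-(A^{-1}w\cdot\nabla\lambda)w.
\]
By our definitions,
\begin{equation}\label{ident}
\nabla u\,A^{-1}+\frac{\partial_t\lambda}\lambda=-\kappa(I-B),\qquad
\frac\lambda{\eps a^d}=\kappa.
\end{equation}
Using the homogeneity of $Q$, we find that \eqref{B} is equivalent to
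\begin{gather}
\partial_tg=\kappa\Big(Q(g,g)-\dv_w\big((I-B)wg\big)\Big)+\RR g,\label{eqg}\\
\RR g=-\dv_y\big(\lambda A^{-1}w\,g\big)+\dv_w\big((A^{-1}w\cdot\nabla\lambda)\,w\,g\big).\notag
\end{gather}
Lemma~\ref{L:frame} gives
\begin{equation}\label{coefR}
\lambda A^{-1}\preceq\eps\kappa\ell^{2d-2},\qquad
\big|\partial_y^\alpha\big((A^{-1})^T\nabla\lambda\big)\big|\lesssim t\,\eps\kappa\ell^{2d-3-|\alpha|}.
\end{equation}
The difference $h=g-G$ solves
\begin{equation}\label{eqh}
\partial_th=\kappa\big(\LL h+\dv_w(Bwh)+Q(h,h)+\dv_w(BwG)\big)+\RR g.
\end{equation}
Finally, let $V=\lambda A\,P(g)$. By \eqref{ident}, and since $A$ commutes with
$\nabla u$,
\begin{equation}\label{eqV}
\partial_t\mu(g)=\mu(\RR g),\qquad\partial_tV=\lambda A\,P(\RR g).
\end{equation}

\subsection{Reduced problem}
The unstable modes are the Taylor coefficients of $V$ on $Z$. We normalize them
as follows, and measure them in the Euclidean norm:
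\[
\JJ(t)=\Big(\eps^{-3/2}\,t^{1/16}\,(\tau-t)^{\frac{|\alpha|}2-d-\frac14}\,
\partial_y^\alpha V(t,z)\Big)_{z\in Z,\ |\alpha|\le2d}.
\]
For $\beta=(\alpha,\gamma)$ we write
$\partial^\beta=\partial_y^\alpha\partial_w^\gamma$ and
$[\beta]=2|\alpha|+|\gamma|$. Given an integer $j$, let
\[
p=3j+3,\qquad q=4j+3,\qquad\II=\{\beta:\ |\alpha|\le j,\ |\beta|\le j+n_0\}.
\]

\begin{proposition}\label{P:red}
There is an integer $j\ge n_0+4d$ with the following property. For every
$\Lambda$ there are $K$ and $\eta_0>0$ such that, for $\eps$ small enough, the
following holds. Let $(u,\tau)$ be admissible, and let $f\ge0$ solve \eqref{B}
with $f(\eps^2,x,v)=\eps^dF_*(x,\eps v)$, where $F_*\in\Sch$ and
\begin{equation}\label{init}
\|F_*-G(w-\eps u(x))\|_{Y^{2j,q+2j}}\le\Lambda\eps^2.
\end{equation}
Assume that $f$ exists and that $|\JJ|\le1$ on $[\eps^2,t_1]$, where
$\eps^2\le t_1<\tau$. Then on $[\eps^2,t_1]\times\T^d$,
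\begin{equation}\label{boot}
\sum_{\beta\in\II}\ell^{|\alpha|}|\partial^\beta h|_{p-[\beta]}\le Kt,\qquad
\mu(g)\ge\frac12,\qquad|h|_3\le1\ \text{ where }\eta\le\eta_0.
\end{equation}
Moreover, $\frac d{dt}|\JJ|>0$ at each time of $[\eps^2,t_1]$ at which
$|\JJ|=1$.
\end{proposition}

Let us translate \eqref{init}. At $t=\eps^2$, the quantities $A-I$, $x-y$ and
$\eps\lambda-1$ are $O(\eps^2)$ in $C^\infty$, and
$g=(\eps a\lambda)^dF_*(x,\eps u(y)+\eps\lambda w)$. Therefore
\begin{equation}\label{initg}
\sum_{|\beta|\le2j}\int|\partial^\beta h(\eps^2)|_{q-[\beta]}\,dy
+\sup_y\sum_{\beta\in\II}|\partial^\beta h(\eps^2)|_{p-[\beta]}\lesssim\eps^2,
\end{equation}
the second term being controlled by the first one since
$W^{d,1}\subset L^\infty$. We also have
$V=a^dA\big(\eps^{-1}P(F_*)(x)-\mu(F_*)(x)u(y)\big)$ at that time, so
\begin{equation}\label{initV}
\|V(\eps^2)\|_{C^j}\lesssim\eps,\qquad
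V(\eps^2)=\eps^{-1}P(F_*)-u+O(\eps^2)\quad\text{in }C^{2d}.
\end{equation}

In the next two sections we assume \eqref{boot} on an interval $[\eps^2,t_2]$
with $t_2\le t_1$, and we improve it strictly. The proposition then follows by
continuity. The constants are chosen in the order $j$, $\eta_0$, $K$, $\eps$.
We write $C_K$ for constants which may depend on $K$ and $\eta_0$. The other
constants do not, and none depends on $\eps$ or $t_2$.

\section{Control of the transport term}\label{s:rough}

\subsection{Energy estimates}
What matters in the next lemma is that the exponent does not depend on $j$.

\begin{lemma}\label{L:rough}
There is $N_0$, depending only on $Q$ and $G$, such that for $|\beta|\le2j-d$,
\[
\ell^{|\alpha|}|\partial^\beta g|_{q-[\beta]-2d}\le C_K(\eps\ell)^{-N_0}.
\]
\end{lemma}

\begin{proof}
For $|\beta|\le2j$, let $g_\beta=\partial^\beta g$, $r_\beta=q-[\beta]\ge3$,
and
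\[
z_\beta=\ell^{|\alpha|}|g_\beta|_{r_\beta},\qquad
z_\beta^+=\ell^{|\alpha|}|g_\beta|_{r_\beta+1}.
\]
For $\beta\ne0$, we differentiate \eqref{eqg}:
\begin{equation}\label{eqbeta}
\partial_tg_\beta=\kappa\Big(2Q(g,g_\beta)-\dv_w\big((I-B)wg_\beta\big)-|\gamma|g_\beta\Big)
+E_1+E_2+\partial^\beta\RR g.
\end{equation}
Here $E_1$ is a sum of terms $\kappa B_{il}\,g_{(\alpha,\gamma')}$ with
$|\gamma'|=|\gamma|$, and $E_2$ gathers the other terms of the Leibniz formula.
We claim that
\begin{equation}\label{E2}
\ell^{|\alpha|}|E_2|_{r_\beta}\le C_K\kappa\sum_{[\beta']<[\beta]}z_{\beta'},\qquad
\ell^{|\alpha|}\big|[\partial^\beta,\RR]g\big|_{r_\beta}\lesssim\eps\kappa\sum_{\beta'}z^+_{\beta'},
\end{equation}
where all indices satisfy $|\beta'|\le2j$.

When a derivative in $y$ falls on $\kappa(I-B)$, the resulting term has at most
one more derivative in $w$, and one factor $w$. Its index satisfies
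$[\beta']\le[\beta]-1$, so it is acceptable. By \eqref{bil}, the quadratic
terms of $E_2$ lead to products
\[
|g_{\beta_1}|_{r_\beta+1}\,|g_{\beta_2}|_0,\qquad
\beta_1+\beta_2\le\beta,\quad\beta_1,\beta_2\ne\beta.
\]
If $|\beta_2|\le j$, we bound the second factor by \eqref{boot}. Otherwise
$|\beta_1|<j$ and $r_\beta+1\le p-[\beta_1]$, and we bound the first factor by
\eqref{boot}. The powers of $\ell$ match by Lemma~\ref{L:frame}. This proves
the first estimate.

Up to a multiplier which is linear in $w$, the operator $\RR$ is a combination
of $w\nabla_y$ and $w^2\nabla_w$. If $(\alpha_0,\gamma_0)\ne0$ derivatives fall
on the coefficient, then in both cases the weight needed on the resulting
$g_{\beta'}$ is $r_{\beta'}+3-2|\alpha_0|-2|\gamma_0|\le r_{\beta'}+1$. The
second estimate in \eqref{E2} follows from \eqref{coefR}.

Now let
$\widehat z_\beta=\ell^{|\alpha|}(|g_\beta|_2+\vartheta_1|g_\beta|_{r_\beta})$.
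We estimate the contribution of the first term of \eqref{eqbeta} to
$\partial_t\widehat z_\beta$ by \eqref{kato} and \eqref{drift}, using
$|g|_0\ge\frac12$. By \eqref{boot}, $|g|_3\le|G|_3+1+C_K\eta$. So the weight
$\jb w^2$ contributes at most $\kappa(C_0+C_K\eta)\widehat z_\beta$, where
$C_0$ depends only on $Q$ and $G$. For the weight $\jb w^{r_\beta}$, we treat
the product $|g|_{r_\beta+1}|g_\beta|_0$ as above, according to whether
$|\beta|\le j$ or not. This weight contributes at most
\[
\vartheta_1\kappa\big(-cz_\beta^++C_K\ell^{|\alpha|}|g_\beta|_0+C_Kz_0\big).
\]
For $\beta=0$ we use \eqref{pov} instead, and the last term is absent. Choose
$\vartheta_1$ with $\vartheta_1C_K\le1$, and set
$\mathcal Z=\sum\vartheta_2^{[\beta]}\widehat z_\beta$. If $\vartheta_2$ is
small, all the terms with $[\beta']<[\beta]$ add up to at most
$\kappa\mathcal Z$. The terms $E_1$ contribute $C\kappa\eta\mathcal Z$, and
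$\partial_t\ell\le0$. Apart from the terms containing $\RR$, we have thus
bounded $\partial_t\mathcal Z$ by
\[
\kappa(C_1+C_K\eta)\mathcal Z-c_K\kappa\sum z^+_\beta,\qquad C_1=C_0+2.
\]

Let $\omega=S^{-C_1}e^{-L\eta}$, with $L=L(K)$ so large that
$\partial_t\omega\le-\kappa(C_1+C_K\eta)\omega$. We multiply by $\omega$ and
integrate in $y$. The operator $\RR$ is in divergence form, and
$|\nabla_y\log(\omega\ell^{|\alpha|})|\le C_K/\ell$. After an integration by
parts, \eqref{coefR} shows that $\RR g_\beta$ contributes at most
$C_K\eps\int\omega\kappa z_\beta^+dy$. For small $\eps$, this term and the
commutator are absorbed. Hence $\int\omega\mathcal Z\,dy$ does not increase. By
\eqref{initg} it is at most $C_K\eps^{-2C_1}$.

Finally $\omega\ge c_K\ell^{2dC_1}$. The embedding $W^{d,1}\subset L^\infty$ on
the ball of center $y$ and radius $\ell(t,y)/2$ gives the lemma, with
$N_0=2dC_1+d$.
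\end{proof}

\subsection{Refined estimate}
We now fix an integer $m\ge12(N_0+2)$, and set $j=3m+2d+n_0$.

\begin{lemma}\label{L:R}
For $\eps$ small and $\beta\in\II$,
\begin{equation}\label{Rsmall}
\ell^{|\alpha|}|\partial^\beta\RR g|_{p-[\beta]}\le\kappa\,t\,(\eps\ell)^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta\in\II$, $\phi=\partial^\beta h$ and $r=p-[\beta]$. By \eqref{boot},
$\ell^{|\alpha|}|\phi|_r\le Kt$. By Lemma~\ref{L:rough} and the choice of $j$,
\[
\ell^{|\alpha|+|\alpha'|}|\partial^{\beta'}\phi|_{r+m}\le C_K(\eps\ell)^{-N_0},\qquad|\beta'|\le m.
\]
A function $\chi$ on $[0,\varrho]$ with values in a Banach space satisfies
$\|\chi'(0)\|\lesssim\varrho^{-1}\sup\|\chi\|+\varrho^{m-1}\sup\|\chi^{(m)}\|$.
Let $R=(\eps\ell)^{-1/12}$. We apply this inequality to translates of $\phi$,
in $y$ with $\varrho=\ell/R$ and in $w$ with $\varrho=1/R$. We then use
$|\cdot|_{r+2}\le R^2|\cdot|_r+R^{2-m}|\cdot|_{r+m}$. For $|\beta'|\le1$, this
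gives
\[
\ell^{|\alpha|+|\alpha'|}|\partial^{\beta'}\phi|_{r+2}
\le C_KR^3\big(t+R^{-m}(\eps\ell)^{-N_0}\big)\le C_K(\eps\ell)^{-1/4}\,t,
\]
because $t\ge\eps^2$. The operator $\RR$ costs one derivative and at most two
powers of $w$. In $\RR G$, each coefficient is differentiated at least once in
$y$, and so carries a factor $t$. By \eqref{coefR}, the left hand side of
\eqref{Rsmall} is therefore at most
$C_K\,\kappa t\,\eps\ell^{2d-3}(\eps\ell)^{-1/4}$. We conclude since
$2d-3\ge1$.
\end{proof}

\section{Estimates along fluid particles}\label{s:point}

Thanks to \eqref{Rsmall}, we may treat $\RR g$ as a source term and $y$ as a
parameter. No constant in this section depends on $K$.

\subsection{Mass and momentum}
Integrating \eqref{eqV}, and using $\int_0^t\ell^{-4/3}dt'\lesssim t$, we get
\begin{equation}\label{mass}
\ell^{|\alpha|}|\partial_y^\alpha\mu(h)|\lesssim\eps^2+\eps^{2/3}t,\qquad|\alpha|\le j.
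\end{equation}
In particular $\mu(g)\ge\frac34$. Next, \eqref{eqV} and \eqref{Rsmall} give
\begin{equation}\label{dtV}
|\partial_t\partial_y^\alpha V|\lesssim\eps^{5/3}\,t^{-1}\ell^{2d-\frac43-|\alpha|},\qquad|\alpha|\le j.
\end{equation}
At a time where $|\JJ|=1$, it follows that
\[
\frac d{dt}|\JJ|\ge\frac1{16t}+\frac1{4(\tau-t)}-\frac{C\eps^{1/6}}{t(\tau-t)}>0.
\]
This is the last assertion of Proposition~\ref{P:red}.

For $2d+1\le|\alpha|\le j$, we integrate \eqref{dtV} in time. The factor
$t^{-1}$ costs $|\log\eps|$, and with \eqref{initV} we obtain
\[
|\partial_y^\alpha V|\lesssim\eps+\eps^{3/2}\ell^{2d+\frac12-|\alpha|}.
\]
For $|\alpha|\le2d$, we use Taylor's formula at a point $z\in Z$ nearest to
$y$. The coefficients are bounded by means of $|\JJ|\le1$ and
$t^{-1/16}\le\eps^{-1/8}$. In the remainder we use the previous estimate at the
order $2d+1$, and the fact that $\ell(t,z+\sigma(y-z))\ge\sigma\ell(t,y)$ for
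$0\le\sigma\le1$. Thus
\[
|\partial_y^\alpha V|\lesssim\eps\,\delta^{2d+1-|\alpha|}+\eps^{11/8}\ell^{2d+\frac12-|\alpha|}.
\]
Since $P(h)=(\lambda A)^{-1}V$ and $(\lambda A)^{-1}\preceq t/(\eps\ell^{2d})$,
we conclude that
\begin{equation}\label{mom}
\ell^{|\alpha|}|\partial_y^\alpha P(h)|\lesssim t\quad(|\alpha|\le j),\qquad
|P(h)|\lesssim\eta+\eps^{3/8}.
\end{equation}

\subsection{Weak shear}
Fix $y$. Since $\eta$ is nondecreasing in $t$, the condition $\eta\le\eta_0$
defines an initial time interval, on which we work first. Let
$X_\alpha=X^{j+n_0-|\alpha|,\,p-2|\alpha|}$. The sum in \eqref{boot} equals
$\sum_{|\alpha|\le j}\ell^{|\alpha|}\|\partial_y^\alpha h\|_{X_\alpha}$. If
$\eta_0$ is small, Proposition~\ref{P:lyap} applies in each $X_\alpha$, with
the time $s=\log S$. We call $\NN_\alpha$ the corresponding norm.

As long as $\|h\|_{X_0}$ is small, $Q(h,h)$ is absorbed by \eqref{bilX}. Then
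\eqref{eqh}, \eqref{Rsmall}, \eqref{mass} and \eqref{mom} give
\[
\partial_t\NN_0(h)+c\kappa\,\NN_0(h)\lesssim\kappa\min\big(t,\eta_0+\eps^{3/8}\big).
\]
The minimum is nondecreasing in $t$. Hence, by \eqref{initg},
\[
\|h\|_{X_0}\lesssim\min\big(t,\eta_0+\eps^{3/8}\big).
\]
For $\eta_0$ and $\eps$ small, this justifies the smallness we assumed, and
gives $|h|_3\le\frac12$.

We now prove by induction on $|\alpha|\le j$ that
\begin{equation}\label{weak}
\ell^{|\alpha|}\|\partial_y^\alpha h\|_{X_\alpha}\lesssim t.
\end{equation}
For $\alpha\neq0$, the function $\phi=\partial_y^\alpha h$ solves
\[
\partial_t\phi=\kappa\big(\LL\phi+\dv_w(Bw\phi)+2Q(h,\phi)+\Phi\big).
\]
Here $\Phi$ consists of $\kappa^{-1}\partial_y^\alpha(\kappa\dv_w(BwG)+\RR g)$
and of terms containing only $\partial_y^{\alpha'}h$ with $|\alpha'|<|\alpha|$.
For such $\alpha'$, the operators $\LL$, $Q$ and $w\nabla_w$ are bounded from
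$X_{\alpha'}$ to $X_\alpha$. So $\ell^{|\alpha|}\|\Phi\|_{X_\alpha}\lesssim t$,
by Lemma~\ref{L:frame}, \eqref{Rsmall} and the induction hypothesis. The term
$Q(h,\phi)$ is bounded by $C\|h\|_{X_0}\|\phi\|_{(X_\alpha)_+}$, and we fix
$\eta_0$ so small that it is absorbed. Since $\ell$ decreases, \eqref{lyap},
\eqref{mass} and \eqref{mom} yield
\[
(\partial_t+c\kappa)\big(\ell^{|\alpha|}\NN_\alpha(\phi)\big)\lesssim\kappa t,
\]
and \eqref{weak} follows.

\subsection{Strong shear}
On the remaining interval $\eta\ge\eta_0$, and $h$ need not be small. However,
$\partial_t\log\eta\approx\kappa$ and $\eta\le2$, so the integral of $\kappa$
over this interval is bounded in terms of $\eta_0$. Gronwall's lemma is then
sufficient.

From \eqref{eqg} and \eqref{Rsmall}, we first bound $|g|_2$, as
$\int Q(g,g)\jb w^2\le0$, and then $|g|_p$ by \eqref{pov}. Next we argue by
induction on $l\ge1$. Let $\zeta_l$ be the sum of the quantities
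$\ell^{|\alpha|}|g_\beta|_{p-l}$ over $\beta\in\II$ with $[\beta]=l$. In
\eqref{eqbeta}, every factor $g_{\beta'}$ of $E_2$ has $\beta'\in\II$ and
$[\beta']<l$, and it appears with weight at most $p-l+1$. It is thus bounded by
the induction hypothesis. By \eqref{kato}, \eqref{drift} and \eqref{Rsmall},
\[
\partial_t\zeta_l\le C\kappa(\zeta_l+1).
\]
At the beginning of the interval, $\zeta_l$ is bounded by \eqref{weak}. Hence
the sum in \eqref{boot} stays below a constant which depends on $\eta_0$ but
not on $K$. Since $t\ge\eta\ge\eta_0$, it is at most $C(\eta_0)t$.

Taking $K$ large, we have improved the three bounds of \eqref{boot}.
Proposition~\ref{P:red} is proved.\qed

\section{Topological argument}\label{s:top}

\subsection{Choice of the flow}
Let $\chi:[0,\infty)\to[0,1]$ be smooth and nonincreasing, with small support
and with $\chi(s)=1-s$ near $0$. For the field
$u=-\sum_{z\in Z}\chi(|y-z|^2)(y-z)$, we have near $z$
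\[
\nabla u+I=(1-\chi)I-2\chi'\,(y-z)\otimes(y-z).
\]
So \eqref{adm} holds with $\tau=1$. It still holds, with a smaller $c_0$, after
a $C^3$-small perturbation whose derivatives of order at most $2$ vanish on
$Z$.

Let $E$ be the space of jets of order $2d$ on $Z$ of vector fields.
Trigonometric polynomials are dense in $C^{2d}$, so there is a linear map
$\xi\mapsto\widehat\xi$ from $E$ to trigonometric polynomials such that
$\widehat\xi$ has jet $\xi$. We approximate $u$ by a trigonometric polynomial
and correct its jet. This gives $u_0$ such that $(u_0,1)$ is admissible. Fix
$D$ such that $u_0$ and all the $\widehat\xi$ belong to $\PP_D$. We apply
Proposition~\ref{P:early} with $n=2j$, $r=q+2j$ and
$M=\|u_0\|_{L^\infty}+1$.

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $R_0$ be large, and then $\eps$ small. For $\xi\in E$ with $|\xi|\le R_0$,
let $F_\xi$ be the solution given by Proposition~\ref{P:early} for the field
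$u_0+\eps\widehat\xi$. Define $f_\xi$ by \eqref{rescale}, and $\JJ_\xi$ by
means of the frame $(u_0,1)$. By \eqref{early}, $F_\xi(s_*)$ satisfies
\eqref{init} with some $\Lambda=\Lambda(R_0)$. By \eqref{initV},
\begin{equation}\label{jet0}
\JJ_\xi(\eps^2)=\eps^{-3/8}\,\Theta\,(\xi+O(1)),
\end{equation}
where $\Theta$ is diagonal, with positive entries of order one, and the term
$O(1)$ is bounded independently of $R_0$.

While $|\JJ_\xi|\le1$ and $t$ stays away from $1$, \eqref{boot} bounds $f_\xi$
in $Y^{2d,2d}$, so the solution continues by Lemma~\ref{L:local}. Suppose that
for every $\xi$ there is a first time $t_\xi\in[\eps^2,1)$ at which
$|\JJ_\xi|\ge1$. By continuous dependence and the last assertion of
Proposition~\ref{P:red}, $t_\xi$ is continuous in $\xi$. Thus
$\xi\mapsto\JJ_\xi(t_\xi)$ is a continuous map from the ball to
$E\setminus\{0\}$. For $|\xi|=R_0$, \eqref{jet0} shows that $t_\xi=\eps^2$, and
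that the map is homotopic in $E\setminus\{0\}$ to the inclusion of the sphere.
This contradicts Brouwer's theorem.

Hence, for some $\xi$, the solution exists and satisfies \eqref{boot} on
$[\eps^2,1)$. At each $y$, the function $g$ has mass at least $\frac12$ and
bounded energy. It is also bounded, since $W^{d,1}(\R^d)\subset L^\infty$. Its
mass and its variance are therefore of order one, and
\[
\rho\approx a^{-d}\approx\ell^{-2d},\qquad
\theta\approx\lambda^2\approx(\eps/t)^2\ell^{4d-4}.
\]
By Lemma~\ref{L:frame}, this is \eqref{rates} in the original units. For
$s\le s_*$, \eqref{rates} follows from \eqref{early} and Lemma~\ref{L:hom}. In
particular $\rho$ is unbounded as $t\to T$, so $T$ is the blow-up time.
Finally, $\|U\|_{L^\infty}\lesssim\eps e^{-(1-C\eps)s_*}\le T^{-1+C\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:stable}]
This time we fix the solution and vary the frame. Averaging over $\Gamma$, we
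may assume that $u_0$ is equivariant, and so is $\widehat\xi$ when $\xi$ lies
in the space $E^\Gamma$ of equivariant jets. Let $U$ correspond to $u_0$ in
Proposition~\ref{P:early}. By continuous dependence, the solution $F$ issued
from any symmetric nonnegative datum close enough to $f_0(w-U(x))$ satisfies
\eqref{early} with $2C$ in place of $C$.

For $\xi\in E^\Gamma$ with $|\xi|\le R_0$, let $u_\xi=u_0-\eps\widehat\xi$. An
equivariant field is odd, and its differential at $0$ is scalar. We may
therefore define $\tau_\xi=1+O(\eps)$ by $\nabla u_\xi(0)=-I/\tau_\xi$, and
\[
\nabla u_\xi+I/\tau_\xi=\nabla u_0+I+O(\eps R_0\delta^2).
\]
So $(u_\xi,\tau_\xi)$ is admissible, after halving $c_0$. Let $\JJ_\xi$ be
computed in this frame. It takes its values in $E^\Gamma$, because $V$ is
equivariant and the normalization depends only on $|\alpha|$. Both \eqref{init}
and \eqref{jet0} still hold. The above argument, carried out in $E^\Gamma$,
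provides $\xi$ such that \eqref{boot} holds on $[\eps^2,\tau_\xi)$. The theorem
follows, with $T'+\eps=\tau_\xi(T+\eps)$.
\end{proof}

\appendix

\section{Some inequalities for the collision operator}\label{s:coll}

\begin{proof}[Proof of Lemma~\ref{L:coll}]
Let $E=\jb v^2+\jb{v_*}^2$. A collision decreases $E$ by a nonnegative amount,
whose average against $b\,d\sigma$ is $c_*|v-v_*|^2$, with $c_*>0$ because
$\ee<1$. Since $r\ge2$,
\[
I_r:=\int\big(\jb{v'}^r+\jb{v_*'}^r\big)b\,d\sigma\le E^{r/2}\Big(1-c_*\frac{|v-v_*|^2}E\Big).
\]
This gives \eqref{bil} by duality. If $\jb v\ge R\jb{v_*}$ with $R$ large, then
$I_r\le(1-c_*/2)\jb v^r$ and $|v-v_*|\ge\jb v/2$. Distinguishing this case, the
symmetric one, and the case where $\jb v\approx\jb{v_*}$, we get
\begin{align*}
|v-v_*|\big(I_r-\jb v^r-\jb{v_*}^r\big)&\le-c\big(\jb v^{r+1}+\jb{v_*}^{r+1}\big)
+C\big(\jb v^r\jb{v_*}+\jb v\jb{v_*}^r\big),\\
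|v-v_*|\big(I_r-\jb v^r+\jb{v_*}^r\big)&\le-c\jb v^{r+1}+C\jb{v_*}^{r+1}.
\end{align*}
Integrating the first line against $g(v)g(v_*)$ gives \eqref{pov}. The left
hand side of \eqref{kato} is at most the integral of the left hand side of the
second line against $|h(v)|g(v_*)$, whence \eqref{kato}.
\end{proof}

\section{Local existence}

\begin{lemma}\label{L:local}
For every nonnegative datum in $\Sch$, \eqref{B} has a unique maximal
nonnegative solution $f\in C([0,T_*);\Sch)$. It depends continuously on the
datum on compact time intervals. If $T_*<\infty$, then $\|f\|_{Y^{2d,2d}}$ is
unbounded.
\end{lemma}

\begin{proof}
Let $n\ge2d$ and $r\ge n+2$. By Lemma~\ref{L:coll}, the nonlinear terms in
$\frac d{dt}\|f\|_{Y^{n,r}}$ are bounded by $\int|f|_1|f|_r\,dx$ and by
integrals
\[
\int|\partial^{\beta_1}f|_{r+1-|\beta_1|-|\beta_2|}\,|\partial^{\beta_2}f|_0\,dx,
\qquad\beta_2\ne0,\quad|\beta_1|+|\beta_2|\le n.
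\]
Using $W^{d,1}\subset L^\infty$, we put the second factor in $L^\infty_x$ if
$|\beta_2|\le d$, and the first one otherwise. This gives
\[
\frac d{dt}\|f\|_{Y^{n,r}}\le C\big(1+\|f\|_{Y^{n,n}}\big)\|f\|_{Y^{n,r}}.
\]
When $n>2d$, the factor put in $L^\infty_x$ is controlled by
$\|f\|_{Y^{n-1,r}}$, which may then replace $\|f\|_{Y^{n,n}}$. Hence
$\|f\|_{Y^{2d,2d+2}}$ is bounded for a short time and, by induction on $n$, all
norms stay bounded as long as $\|f\|_{Y^{2d,2d}}$ does.

Replace $|v-v_*|$ by $\min(|v-v_*|,L)$ in the collision rate. The operator is
then bounded on $Y^{n,r}$, and Picard's iteration gives a nonnegative solution.
Lemma~\ref{L:coll} remains true with $c_r=0$, uniformly in $L$. So do the above
bounds, and we let $L\to\infty$ by compactness. For two solutions, \eqref{kato}
gives
\[
\frac d{dt}\int|f-\widetilde f|_2\,dx\le C\sup_x|f+\widetilde f|_3\int|f-\widetilde f|_2\,dx.
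\]
This implies uniqueness and, by interpolation, continuous dependence.
\end{proof}

The same truncation solves the linear equations of \S\ref{s:lin} and
\S\ref{s:early} in $\Sch$, and defines $e^{s\LL}$ on $X^{n,r}$. By
\eqref{kato}, their solutions are unique in $C(L^1(\jb w^3dw))$, so this
semigroup agrees with the one of \cite{MM09}.

\end{document}
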